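\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\tensor}{\mathbin{\otimes}}
\newcommand{\closure}[1]{\overline{#1}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\sheafhom}{\mathcal{H}om}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
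\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ch}{ch}

\title[Maximal $\mu$-invariants and the BSD conjecture]
{On maximal $\mu$-invariants and the Birch--Swinnerton-Dyer conjecture
for elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G40 (Primary) 11R23, 14C25, 14J27, 14N35 (Secondary)}
\keywords{Iwasawa invariants; Birch--Swinnerton-Dyer conjecture;
Tate conjecture; supersingular surfaces; Quot schemes}

\begin{document}

\begin{abstract}
We prove the Birch--Swinnerton-Dyer conjecture for elliptic curves over global function fields whose $L$-functions are supersingular. These are the curves whose Iwasawa $\mu$-invariants are as large as their heights allow. There is no restriction on the rank or the characteristic. In geometric terms, a supersingular elliptic surface has Picard number equal to its second Betti number. This extends Artin's theorem on elliptic K3 surfaces to arbitrary geometric genus.
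\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

Ghosh--Ray--Suzuki \cite{GRS26} determine how the Iwasawa $\mu$-invariant of an abelian variety over a function field varies in an isogeny class. They also give a direct proof that the truth of the Birch--Swinnerton-Dyer conjecture depends only on the isogeny class. The conjecture itself is open, even for elliptic curves. By Tate \cite{Tat66a}, Milne \cite{Mil75} and Kato--Trihan \cite{KT03}, all of it follows once enough rational points are known to exist. Now the $\mu$-invariant is the dimension of a group scheme, the Tate--Shafarevich scheme (\cite{Suz20}, \cite[Theorem 2.4.3]{LLSTT21}). In this paper, we will use this scheme as a parameter space to prove the existence of rational points.

Let $X$ be a proper smooth geometrically connected curve of genus $g$ over a perfect field $k$ of characteristic $p > 0$, with function field $K$. Let $E$ be an elliptic curve over $K$ with N\'eron model $\cE$ and minimal regular model $S \to X$. Let $\mu_{E/K}$ be the dimension of the Tate--Shafarevich scheme $\mathbf{H}^{1}(X, \cE)$. If $E$ has bad reduction somewhere, then the geometric genus of $S$ is
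\[
	p_{g} = - \deg(\Lie \cE) + g - 1.
\]
The isogeny formula of \cite{GRS26} shows that $p_{g} - \mu_{E/K}$ is an isogeny invariant.

Suppose that $k$ has $q$ elements. The reciprocal roots of the numerator of the $L$-function $L(E, t)$ have absolute value $q$. We call $L(E, t)$ \emph{supersingular} if each of them is $q$ times a root of unity. When $E$ has bad reduction somewhere, the $\mu$-invariant formula of \cite{LLSTT21} says that $\mu_{E/K} \le p_{g}$, with equality exactly when $L(E, t)$ is supersingular. Our main result is the following:

\begin{theorem}[Theorem \ref{0020}] \label{0001}
Assume that $k$ is finite and $L(E, t)$ is supersingular. Then the rank of $E(K)$ equals the order of $L(E, t)$ at $t = q^{-1}$, the Tate--Shafarevich group of $E$ is finite, and the Birch--Swinnerton-Dyer formula for the leading coefficient holds.
\end{theorem}

Let $\mathfrak{n}$ be the conductor of $E$, and suppose $\mathfrak{n} \ne 0$. The degree $4 g - 4 + \deg \mathfrak{n}$ of $L(E, t)$ bounds both the analytic rank and the Mordell--Weil rank. The theorem says that if the first attains this bound, then so does the second.

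We will deduce it from a statement over a general base field. Let $\rho$ denote the Picard number and $b_{2}$ the second Betti number.

\begin{theorem}[Theorem \ref{0019}] \label{0002}
Assume that $E$ has bad reduction somewhere and $\mu_{E/K} = p_{g}$. Then $\rho(S_{\closure{k}}) = b_{2}(S_{\closure{k}})$.
\end{theorem}

Following Artin \cite{Art74}, call a surface supersingular if its formal Brauer group is unipotent or, equivalently, all slopes of its second crystalline cohomology are $1$. The Tate conjecture predicts that such a surface has $\rho = b_{2}$.

\begin{theorem}[Theorem \ref{0021}] \label{0003}
The equality $\rho = b_{2}$ holds for the following supersingular surfaces:
\begin{enumerate}
\item minimal elliptic surfaces with a section and a singular fiber, over any algebraically closed field of characteristic $p$;
\item all surfaces not of general type, over the algebraic closure of a finite field.
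\end{enumerate}
\end{theorem}

Artin \cite{Art74} proves this for elliptic K3 surfaces, building on \cite{ASD73}. For other K3 surfaces, it is due to Maulik, Charles, Madapusi Pera and Kim--Madapusi Pera (\cite{Mau14}, \cite{Cha13}, \cite{Mad15}, \cite{KM16}). These proofs depend on the triviality of the canonical bundle. For large $p_{g}$, the cases of large rank known to us are special families, such as those of Shioda \cite{Shi86} and Ulmer \cite{Ulm02}, where the surface is dominated by a product of curves and \cite{Tat66b} applies. Theorem \ref{0001} assumes nothing about $E$ beyond its $L$-function.

Here is an outline of the proof of Theorem \ref{0002}. The torsors under $E$ give a family of surfaces over a variety $U$ of dimension $\mu_{E/K}$. Only finitely many members have a divisor whose degree over $X$ is prime to $p$, and this stays true when $U$ is compactified. We apply torus localization to a Quot scheme of $\Order^{2}$ on this family. The fixed components correspond to decompositions of a divisor class into two parts. If the parts have degrees divisible by $p$, then the contribution is divisible by a very high power of $p$. This gives a congruence among the remaining contributions, which need not vanish because $\dim U = p_{g}$. If $\rho < b_{2}$, then every polynomial on the N\'eron--Severi group extends to a harmonic polynomial on $H^{2}$. Using this, we cancel all contributions except those of one explicit type, and these violate the congruence.

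Several ingredients are borrowed. The families of torsors go back to Artin \cite{Art74}. For K3 surfaces, they are the Artin--Tate families of Bragg--Lieblich \cite{BL18}, which Zou \cite{Zou26} uses to prove unirationality in Artin invariant at most nine. Detecting line bundles through split rank two objects is an idea of Donaldson \cite{Don83}, developed algebraically by Mochizuki \cite{Moc09}. Localization on Quot schemes of surfaces with a reduced virtual class appears in Marian--Oprea--Pandharipande \cite{MOP17}, and we use the recursion of Ellingsrud--G\"ottsche--Lehn \cite{EGL01}. We claim no novelty for obtaining relations between the diagonal and divisor classes by such localizations. What we add is the use of the Tate--Shafarevich scheme to cancel the obstruction space $H^{2}(S, \Order_{S})$, and the $p$-adic estimate that replaces any knowledge of virtual classes at infinity.

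Our method says nothing when $\mu_{E/K} < p_{g}$, and we have not been able to extend it to abelian varieties of higher dimension.


\section{Notation and conventions}

Until Section \ref{0022}, the field $k$ is algebraically closed of characteristic $p > 0$. Varieties are integral. A modification is a projective birational morphism, and an alteration is a projective surjective generically finite morphism. Picard groups are written additively. For a divisor class $D$ on a surface, we set $\chi(D) = \chi(\Order(D))$. The $p$-adic valuation is $v_{p}$.

We write $A_{\ast}^{\Gm}$ for integral equivariant Chow groups, $\zz$ for the standard character of $\Gm$, and $z = c_{1}(\zz)$. For a $\Gm$-scheme $Y$, pushforward from the fixed locus is an isomorphism on Chow groups after tensoring with $\Q[z^{\pm 1}]$ (\cite{EG98}).

We use virtual classes in the sense of \cite{BF97} and two standard facts, both valid in any characteristic. First, the virtual class of a quasi-projective scheme $Y$ depends only on $Y$ and the K-theory class $T^{\vir}$ of the virtual tangent complex. Indeed, it is a component of $c(T^{\vir})^{-1} \cap c_{F}(Y)$, where $c_{F}$ is Fulton's class (\cite[Theorem 4.6]{Sie04}). Second, for an equivariant perfect obstruction theory, $[Y]^{\vir}$ is the sum of the classes $[F]^{\vir} / e(N_{F}^{\vir})$ over the components $F$ of the fixed locus (\cite{GP99}, \cite{AKLPR}).

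\begin{proposition} \label{0004}
Let $Y$ be a normal variety. Let $Z \to Y$ be a smooth separated morphism of finite type with geometrically irreducible fibers.
\begin{enumerate}
\item \label{0005} A Weil divisor on $Z$ that is Cartier at the generic point of every fiber is Cartier. In particular, a line bundle on an open subset meeting every fiber extends to $Z$.
\item \label{0006} A line bundle on $Z$ that is trivial on the generic fiber comes from $Y$.
\item \label{0007} A line bundle on the generic fiber extends to $Z \times_{Y} Y'$ for some normal modification $Y' \to Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part \eqref{0005} follows from the Ramanujam--Samuel theorem (\cite[21.14.1, 21.14.3]{EGA}). In \eqref{0006}, the line bundle is the pullback of a Weil divisor on $Y$, which is Cartier by flat descent. For \eqref{0007}, write the line bundle as a difference of two effective divisors, make their closures flat by a modification, and apply \eqref{0005}.
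\end{proof}


\section{Families of torsors}
\label{0008}

Let $\pi \colon S \to X$ be the minimal model of an elliptic curve $E / K$ with bad reduction somewhere, and let $\sigma$ be its zero section. Then $\Pic^{0}_{S} = \Pic^{0}_{X}$, and the canonical bundle of $S$ comes from $X$. In this section, we will turn the Tate--Shafarevich scheme into a family of surfaces.

By \cite{Mil76} and \cite[Lemma 1.8]{Mil86}, the \'etale sheafification of the functor $T \mapsto H^{2}_{\mathrm{fppf}}(S \times T, \mu_{p^{n}})$ on perfect $k$-schemes is the perfection $G_{n}$ of an affine algebraic group. For an algebraically closed extension $k' / k$, we have an exact sequence
\begin{equation} \label{0009}
	0 \to \NS(S) / p^{n} \to G_{n}(k') \to \Br(S_{k'})[p^{n}] \to 0.
\end{equation}

\begin{proposition} \label{0010}
We have $\dim G_{n} = \mu_{E/K}$ for all large $n$.
\end{proposition}

\begin{proof}
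The group $\Br(S_{k'}) \cong H^{1}(X_{k'}, \cE)$ (\cite[Section 4]{Gro68}) is the group of $k'$-points of $\mathbf{H}^{1}(X, \cE)$. The identity component of this scheme is killed by a power of $p$ (\cite[Theorem 3.4.1]{Suz20}). The dimension of a perfect group scheme is the largest transcendence degree of the minimal algebraically closed field of definition of a point. Hence the result follows from \eqref{0009}.
\end{proof}

From now until Section \ref{0022}, assume that $\mu_{E/K} = p_{g}$. Fix $n$ with $\dim G_{n} = p_{g}$. Write the identity component of $G_{n}$ as the perfection of a smooth affine variety $U_{0}$. In the Leray spectral sequence for $\mu_{p^{n}}$ over perfect schemes, the sheaf $R^{0}$ is zero and $R^{1}$ is the constant group $\Pic(S)[p^{n}]$. A constant $p$-group has no $H^{2}$ on an affine scheme of characteristic $p$. Hence the tautological point of $G_{n}$ comes from a class in $H^{2}(S \times U, \mu_{p^{n}})$ for some Frobenius cover $U \to U_{0}$. Let $\bb \in \Br(S \times U)[p^{n}]$ be its image. After subtracting a class from $X \times U$, we may assume that $\sigma^{\ast} \bb = 0$. By Tsen's theorem, this does not change $\bb$ on geometric fibers over $U$.

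The relative Picard space of $\bb$-twisted line bundles is smooth and surjective over $X \times U$, since the fibers of $\pi$ are curves. Hence it is a torsor under $\Pic_{S/X}$. The map $\mathcal{L} \mapsto \mathcal{L}(- (\deg \mathcal{L}) \sigma)$ on the generic fiber extends to $\Pic_{S/X} \to \cE$ by the N\'eron property. Thus we obtain a class $\xi \in H^{1}(X \times U, \cE)[p^{n}]$. The group $\cE$ acts on $S$ (\cite[Lemma 10.2.12]{Liu02}). Let
\[
	\pi \colon \cS^{\flat} \to X \times U
\]
be the twist of $S \times U$ by $\xi$. It is an algebraic space, proper and smooth over $U$, and isomorphic to $S \times U$ \'etale locally on $X \times U$. Its fibers over $U$ have $h^{1}(\Order) = g$ and $h^{2}(\Order) = p_{g}$, and their canonical bundles come from $X$.

Let $\Lambda \subset U$ be the set of points over which $\bb$ is geometrically trivial. By \eqref{0009}, it is a finite non-empty set of closed points. The fiber of $\cS^{\flat}$ over a point of $\Lambda$ is isomorphic to $S$. Any other geometric fiber is a model of a non-trivial torsor of $p$-power order, so \emph{all of its divisors have degree over $X$ divisible by $p$}.

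\begin{proposition} \label{0011}
After replacing $U$ by a finite cover that is a smooth variety, the following hold.
\begin{enumerate}
\item The map $\Pic(\cS^{\flat})_{\Q} \to \NS(\cS^{\flat}_{u})_{\Q}$ is surjective for all $u \in \Lambda$, and $\pi$ is projective.
\item The morphism $\cS^{\flat} \to U$ has four sections lying over distinct points $x_{0}, \dots, x_{3} \in X$ of good reduction.
\item \label{0012} Let $O$ be a discrete valuation ring over $k$ with fraction field $K_{O}$. If $u \in U(K_{O})$ and $\bb_{u}$ extends to $\Br(S_{O})$, then $u \in U(O)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By the Shioda--Tate formula, the geometric generic fiber has Picard number at least $\rho(S)$. Hence specialization to $u \in \Lambda$ is an isomorphism on $\NS_{\Q}$. The group $\pi_{1}(U)$ acts on the generic N\'eron--Severi group through a finite quotient. After a finite \'etale cover, every class has a multiple that is defined over $k(U)$, and this multiple extends to the regular space $\cS^{\flat}$. A class that is ample on the generic fiber has positive degree on every component of every fiber of $\pi$, by the local product structure. So it is $\pi$-ample.

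(2) Over $\{x_{i}\} \times U$, we have a torsor under a constant elliptic curve, induced from a torsor under its $p^{n}$-torsion. It splits after a Frobenius cover and a finite \'etale cover.

(3) Lift the extension to $H^{2}(S_{O}, \mu_{p^{n}})$. We get a point of $G_{n}$ over the perfection of $O$. By \eqref{0009}, it differs from the image of $u$ by a $k$-point. Hence the image of $u$ in $U_{0}$ is integral, and so is $u$, since $U \to U_{0}$ is finite.
\end{proof}

Let $\cS$ be the blow-up of $\cS^{\flat}$ along the four sections, with exceptional divisors $\varepsilon_{0}, \dots, \varepsilon_{3}$. Let $S_{u}$ be its fiber over $u \in U$. Let $f$ be the class of a fiber of $\pi$ and $\kappa$ the relative canonical class over $U$. Numerically, $\kappa$ is $\sum_{i} \varepsilon_{i}$ plus an integer multiple of $f$. Set $e(D) = D \cdot f$. We use $\Pic(\cS)_{\Q}$ to identify the spaces $\NS(S_{u})_{\Q}$, $u \in \Lambda$, with each other.

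Fix a $\pi$-ample class $H_{0}$ on $\cS^{\flat}$ whose degree $d = e(H_{0})$ is divisible by $4 p$. Set
\[
	H = H_{0} - \varepsilon_{0} - 2 (\varepsilon_{1} + \varepsilon_{2} + \varepsilon_{3}),
	\qquad
	\alpha_{i} = d (\varepsilon_{i} - \varepsilon_{0}) - f \quad (i = 1, 2, 3).
\]
Then $H$ is $\pi$-ample on $\cS$. The classes $\alpha_{i}$ are linearly independent and orthogonal to $H$, $f$ and $\kappa$. For $D \in \NS(S_{u})$, set $y(D) = (\alpha_{i} \cdot D)_{i} \in \Z^{3}$. We have
\begin{equation} \label{0013}
	y(D) \equiv - e(D) \cdot (1, 1, 1) \pmod{d}.
\end{equation}


\section{Degeneration of the torsors at infinity}

We keep the notation of Section \ref{0008}. We will compactify $U$ and show that the fibration becomes inseparable along the boundary.

\begin{proposition} \label{0014}
There exist a normal projective variety $B$, a dense open $B^{\circ} \subset B$ with an alteration $B^{\circ} \to U$, a projective morphism $\pi \colon \closure{\cS} \to X \times B$ extending $\cS \times_{U} B^{\circ} \to X \times B^{\circ}$, and an open $V \subset X \times B$ containing $X \times B^{\circ}$, such that $\cS_{V} := \pi^{-1}(V)$ has the following properties.
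\begin{enumerate}
\item The morphism $\cS_{V} \to B$ is smooth and surjective with geometrically irreducible fibers, each of which dominates $X$.
\item For any point $b \in B \setminus B^{\circ}$, every element of $K$ is a $p$-th power in the function field of the fiber of $\cS_{V}$ over $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X^{\circ} \subset X$ be the locus of good reduction with $x_{0}, \dots, x_{3}$ removed, and let $\cE^{\circ}$ be the elliptic scheme over it. Since $p^{n} \xi = 0$, multiplication by $p^{n}$ gives a finite morphism $\cS|_{X^{\circ} \times U} \to \cE^{\circ} \times U$. Let $\closure{U}$ be a projective compactification of $U$ whose boundary supports a Cartier divisor.

We apply the reduced fiber theorem (\cite[Theorem 2.1$'$]{BLR95}, in the form of \cite[Section 3.5]{Tem10}). It says that a family with geometrically reduced generic fiber becomes flat with geometrically reduced fibers after an alteration of the base and a finite modification of the total space. Hence we get a normal alteration $B \to \closure{U}$ and a finite $\cE^{\circ} \times B$-scheme $Z$ that is flat over $B$ with geometrically reduced fibers and agrees generically with the pullback of $\cS$. By Serre's criterion, $Z$ is normal. So it is the normalization of $\cE^{\circ} \times B$ in its function field. Let $B^{\circ}$ be the preimage of $U$. Then $Z$ agrees with the pullback of $\cS$ over $X^{\circ} \times B^{\circ}$.

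The scheme $\cE^{\circ} \times_{X^{\circ}} Z$ is normal, so the action of $E$ extends to $Z$. The geometric fibers of $Z \to X^{\circ} \times B$ are connected by Zariski's theorem. Every orbit in such a fiber is a proper curve, hence an irreducible component. So each fiber is a single orbit. The smooth locus of $Z \to B$ is stable under the action. It is therefore the preimage of an open $V^{\circ} \subset X^{\circ} \times B$, which meets every $X \times \{b\}$ because the fibers over $B$ are geometrically reduced. Set $V = V^{\circ} \cup (X \times B^{\circ})$, and glue $Z|_{V^{\circ}}$ with $\cS \times_{U} B^{\circ}$ to get $\cS_{V}$. This satisfies (1). After a modification of $B$, the class $H$ extends to $\cS_{V}$ by Proposition \ref{0004}. The extension is $\pi$-ample, since the new fibers of $\pi$ are irreducible. Embed $\cS_{V}$ in a projective space over $V$ and let $\closure{\cS}$ be its closure over $X \times B$.

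We claim that $d \pi = 0$ on the fiber over any $b \notin B^{\circ}$. Otherwise $\cS_{V} \to V$ is smooth at some point over $b$. This is an open condition on $b$, so we may assume that $b$ has codimension one in $B$. Let $O = \Order_{B, b}$, and let $R$ be the local ring of $X \times B$ at the generic point of $X \times \{b\}$. By smoothness, the torsor $\xi$ has a point over the fraction field of the strict henselization of $R$. Hence its generic class comes from $H^{1}(R, \cE)$. By the Leray spectral sequence and the section $\sigma$, this class comes from an element of $\Br(S \times_{X} \Spec R)$ that is trivial along $\sigma$. This element agrees with $\bb$ generically. So $\bb$ is unramified in codimension one on the regular scheme $S_{O}$, and it extends to $S_{O}$ by purity (\cite{Ces19}). Proposition \ref{0011} \eqref{0012} now gives $b \in B^{\circ}$, a contradiction.

The claim means that $K \subset k(b) \cdot K_{b}^{p}$, where $K_{b}$ is the function field of the fiber. Replacing $B$ by its Frobenius cover replaces each $k(b)$ by $k(b)^{1/p}$. This gives (2).
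\end{proof}


\section{Determinants of cohomology modulo $p$}

Fix the objects of Proposition \ref{0014} and a point $x \in X(k)$. Let $Y$ be a projective variety over $B$. Let $\Gamma \subset \closure{\cS} \times_{B} Y$ be a closed subscheme, flat over $Y$, with fibers of dimension at most one. Then $R \pi_{\ast} \Order_{\Gamma}$ is a perfect complex on $X \times Y$. Let $e(\Gamma)$ be its rank, and set
\[
	\lambda(\Gamma) = (\det R \pi_{\ast} \Order_{\Gamma})|_{\{x\} \times Y} \in \Pic(Y).
\]
Let $b \in B$ be the image of the generic point of $Y$. If $b \in B^{\circ}$, then the generic member of $\Gamma$ lies on a smooth surface, and its ideal is $\Order(-D) I_{Z}$ with $D$ an effective divisor and $Z$ finite. In this case, let $n(\Gamma)$ be the length of $Z$. Otherwise, set $n(\Gamma) = 0$.

\begin{proposition} \label{0015}
There exists a constant $C_{0}$, independent of $Y$ and $\Gamma$, such that the following hold.
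\begin{enumerate}
\item If $b$ does not lie over $\Lambda$, then $p \mid e(\Gamma)$.
\item If $p \mid e(\Gamma)$, then there exist a modification $Y' \to Y$ and a morphism $\varphi \colon Y' \to Y_{0}$ to a projective scheme of dimension at most $n(\Gamma) + C_{0}$ such that
\[
	\lambda(\Gamma)|_{Y'} \in p \Pic(Y') + \varphi^{\ast} \Pic(Y_{0}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may freely replace $Y$ by normal modifications. Let $V_{Y}$ and $\cS_{Y}$ be the base changes of $V$ and $\cS_{V}$ to $Y$. The scheme $\cS_{Y}$ is normal and integral.

First assume that $b \notin B^{\circ}$. By Proposition \ref{0014} (2), the morphism $\cS_{Y} \to X$ factors through the Frobenius cover $X' \to X$ of degree $p$. This gives (1). The complex $R \pi_{\ast} \Order_{\Gamma}$ on $V_{Y}$ is the pushforward of a perfect complex on the preimage of $V_{Y}$ in $X' \times Y$. The determinant of the latter extends to a line bundle $\lambda'$ on $X' \times Y$ by Proposition \ref{0004} \eqref{0005}. Hence, up to a line bundle from $X$, we have
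\[
	\det R \pi_{\ast} \Order_{\Gamma} = \mathrm{Nm}_{X'/X}(\lambda') + \sum_{i} a_{i} W_{i}
\]
on $X \times Y$, where $a_{i} \in \Z$ and the $W_{i}$ are the codimension one components of the complement of $V_{Y}$. On $\{x\} \times Y$, the norm restricts to $p$ times a line bundle. The $W_{i}$ are relative effective Cartier divisors, so they define a morphism from $Y$ to a product of symmetric powers of $X$. Over a given geometric point of $B$, they are supported on a fixed finite subset of $X$. Hence the image $Y_{0}$ of this morphism has dimension at most $\dim B$. This gives (2).

Next assume that $b \in B^{\circ}$. We saw (1) in Section \ref{0008}. Let $S_{b}$ be the fiber over $b$. Choose a non-empty finite subscheme of $S_{b}$ whose degree is bounded independently of $b$. Line bundles trivialized along it have a fine moduli scheme of bounded dimension over $k(b)$. Hence $\Order(D)$ descends to a finitely generated subfield of $k(Y)$ that contains $k(b)$ and has transcendence degree over $k$ at most some constant $C_{0} \ge \dim B$. By Proposition \ref{0004} \eqref{0007}, this field has a normal projective model $B'$ over $B$ such that the descended bundle extends to a line bundle $\mathcal{M}$ on $\cS_{V} \times_{B} B'$. We may assume that $Y$ maps to $B'$.

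Let $\cD \subset \cS_{Y}$ be the closure of $D$. It lies in $\Gamma$, so it contains no fiber over $Y$. By Proposition \ref{0004}, it is Cartier and $\Order(\cD) \cong \mathcal{M} \tensor \mathcal{H}$ with $\mathcal{H} \in \Pic(Y)$. Since the fibers of $\pi$ have genus one, $R \pi_{\ast} \mathcal{M}^{-1}$ has rank $- e(\Gamma)$. The kernel of $\Order_{\Gamma} \to \Order_{\cD}$ on $\cS_{Y}$ is supported on the closure of $Z$, by flatness of $\Gamma$. Therefore, on $V_{Y}$,
\[
	\det R \pi_{\ast} \Order_{\Gamma}
	= \bigl( \det R \pi_{\ast} \Order - \det R \pi_{\ast} \mathcal{M}^{-1} \bigr)
	- e(\Gamma) \mathcal{H} + W,
\]
where $W$ is the closure of the divisor $\pi_{\ast} [Z]$ of degree $n(\Gamma)$. The first term comes from a line bundle on $X \times B'$, by Proposition \ref{0004} \eqref{0005}. After a modification, $W$ comes from a morphism $Y \to \Sym^{n(\Gamma)} X$. The complement of $V_{Y}$ in $X \times Y$ has codimension at least two, so the equality holds on $X \times Y$. We may thus take $Y_{0} = B' \times \Sym^{n(\Gamma)} X$.
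\end{proof}


\section{A congruence on Quot schemes}

Let $M = H + N f$, where $N$ is so large that $M$ is ample on all $S_{u}$. Let $c \ge 0$ be an integer. Let $Q$ be the projective $U$-scheme of exact sequences
\[
	0 \to \cF \to \Order \oplus \Order \tensor \zz \to \cG \to 0
\]
on the fibers of $\cS \to U$ such that $\cG$ is torsion, $\det \cF = -M$ in $\Pic_{\cS/U}$, and $c_{2}(\cF) = c$. The group $\Gm$ acts on $Q$ as indicated. We use the same letters for the universal sheaves, and $\pr$ for projections along the surface. In this section, we will construct a virtual class on $Q$ and prove a congruence for its localization.

\begin{proposition} \label{0016}
The scheme $Q$ has an equivariant perfect obstruction theory with
\[
	T^{\vir} = T_{U} + R \pr_{\ast} R \sheafhom(\cF, \cG) - R^{1} \pr_{\ast} \Order + R^{2} \pr_{\ast} \Order.
\]
Its virtual dimension is $2 c - \kappa \cdot H + 2 p_{g} - g$.
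\end{proposition}

\begin{proof}
Atiyah classes give obstruction theories relative to $U$ for the Quot scheme and for $\Pic_{\cS/U}$, dual to $R \pr_{\ast} R \sheafhom(\cF, \cG)$ and $(\tau_{\ge 1} R \pr_{\ast} \Order)[1]$. They are compatible with the determinant, the comparison map being the connecting map followed by the trace (\cite{Kuh24}). The mapping fiber is thus dual to an obstruction theory for the Quot scheme relative to $\Pic_{\cS/U}$, and by base change for $Q$ relative to $U$.

We check at closed points that the mapping fiber has amplitude in $[0, 1]$. The group $\Ext^{2}(\cF, \cG)$ is dual to $\Hom(\cG, \cF(\kappa)) = 0$. The map $\Ext^{1}(\cF, \cG) \to H^{2}(\Order)$ is dual to
\[
	H^{0}(\Order(\kappa)) \to \Hom(\cF, \cF(\kappa)) \to \Ext^{1}(\cG, \cF(\kappa)).
\]
If a $2$-form lies in the kernel, then multiplication by it maps $\Order^{2}$ into $\cF(\kappa)$, so it annihilates $\cG$. But canonical divisors are vertical and the support of $\cG$ dominates $X$. Hence the kernel is zero, and the amplitude is as required. Finally, Riemann--Roch gives $\chi(\cF, \cG) = 2 c - \kappa \cdot M$.
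\end{proof}

At a fixed point, we have $\cG = \Order_{\Gamma_{1}} \oplus \Order_{\Gamma_{2}} \tensor \zz$. The integers $e_{i} = e(\Gamma_{i})$ are locally constant and $e_{1} + e_{2} = d$. Call a connected component of the fixed locus \emph{special} if $p \nmid e_{1}$. Special components lie over $\Lambda$, so they are projective. Let $\eta$ be the equivariant first Chern class of $(\det R \pi_{\ast} \cG)|_{\{x\} \times Q}$. On the fixed locus,
\begin{equation} \label{0017}
	\eta = \lambda(\Gamma_{1}) + \lambda(\Gamma_{2}) + e_{2} z.
\end{equation}

\begin{proposition} \label{0018}
There exists a constant $C_{1}$, independent of $N$ and $c$, with the following property. Let $Z \in A^{\Gm}_{\delta}(Q)$, and let $Z_{F} \in A_{\ast}(F) \tensor \Q[z^{\pm 1}]$ be its localization at a component $F$ of the fixed locus. For $0 \le m < \delta$, write
\[
	\sum_{F \text{ special}} \int \eta^{m} \cap Z_{F} = I \cdot z^{m - \delta},
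	\qquad I \in \Q.
\]
Then $v_{p}(I) \ge m - c - C_{1}$.
\end{proposition}

\begin{proof}
Let $\closure{Q}$ be the closure of $Q \times_{U} B^{\circ}$ in the relative Quot scheme of $\Order^{2}$ on $\closure{\cS} / B$. It is a projective $\Gm$-scheme. The class $\eta$, the formula \eqref{0017} and the notion of a special component extend to it. Since $U$ is smooth, $Z$ has a refined pullback to $Q \times_{U} B^{\circ}$, whose pushforward to $Q$ is $\deg(B^{\circ} / U) Z$. Extend this pullback in any way to a class $\closure{Z} \in A^{\Gm}_{\delta}(\closure{Q})$. By Proposition \ref{0015} (1), the special components of $\closure{Q}$ lie over $\Lambda$. Hence they contribute $\deg(B^{\circ} / U) I z^{m - \delta}$ to $\int \eta^{m} \cap \closure{Z}$. This integral is zero since $m < \delta$. So it is enough to show that the other components contribute a multiple of $p^{m - c - 2 C_{0}}$.

A subsheaf of $\Order \oplus \Order \tensor \zz$ stable under a non-trivial subgroup scheme of $\Gm$ splits into eigensheaves. Hence $\Gm$ acts freely outside the fixed locus, and $z$ is nilpotent on the equivariant Chow groups there. It follows that a power of $z$ times $\closure{Z}$ is a $\Z[z]$-linear combination of subvarieties $Y$ of the fixed locus.

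Let $Y$ be such a subvariety in a non-special component. If its generic point lies over $B^{\circ}$, then $n(\Gamma_{1}) + n(\Gamma_{2}) = c - D_{1} \cdot D_{2}$, where $D_{1}$ and $D_{2}$ are the divisorial parts. These divisors are effective with ample sum, so $D_{1} \cdot D_{2} \ge 0$ by the Hodge index theorem. Thus $n(\Gamma_{1}) + n(\Gamma_{2}) \le c$ in all cases. By Proposition \ref{0015} (2) and \eqref{0017}, on a modification of $Y$ we have $\eta = p \eta' + \eta''$, with $\eta'$ an integral equivariant class and $\eta''$ a line bundle pulled back from a scheme of dimension at most $c + 2 C_{0}$. Hence $\int_{Y} \eta^{m}$ is divisible by $p^{m - c - 2 C_{0}}$.
\end{proof}


\section{Virtual classes of special components}
\label{0023}

We will describe the special part of the fixed locus of $Q$. A flat family of ideal sheaves on smooth surfaces factors uniquely as the ideal of a relative effective Cartier divisor times the ideal of a finite flat subscheme (\cite{Fog68}, \cite[Lemma 6.13]{Kol90}). Hence the special part is the disjoint union of the schemes
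\[
	F(u, D, n_{1}, n_{2}) = \Div(u, D) \times_{U} \cS^{[n_{1}]} \times_{U} \cS^{[n_{2}]}.
\]
Here $u \in \Lambda$, $D \in \NS(S_{u})$, $p \nmid e(D)$, $0 < e(D) < d$ and
\[
	n_{1} + n_{2} = c - D \cdot (M - D).
\]
The schemes $\cS^{[n_{i}]}$ are relative Hilbert schemes of points, which are smooth over $U$. The scheme $\Div(u, D)$ parametrizes pairs of effective divisors $(\cD_{1}, \cD_{2})$ with sum linearly equivalent to $M$ such that $\Order(\cD_{1})$ lies in the connected component $\cN$ of $\Pic_{\cS/U}$ corresponding to $(u, D)$.

Since $p \nmid e(D)$, the scheme $\cN$ is supported over $u$, so its reduced subscheme is a torsor under $\Pic^{0}_{X}$. By deformation theory, $\cN$ is locally defined by $p_{g}$ equations in a smooth scheme of dimension $\dim U + g$. \emph{Since $\dim U = p_{g}$, it is a local complete intersection}, with tangent class $T_{U} + R^{1} \pr_{\ast} \Order - R^{2} \pr_{\ast} \Order$. Let $\nu(u, D) \ge 1$ be its multiplicity. This number does not change if we add to $D$ a class from $\Pic(\cS)$. So it takes only finitely many values.

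Let $\mathcal{M}_{1}$ be a Poincar\'e bundle on $\cS \times_{U} \cN$, and let $\mathcal{M}_{2} = \Order(M) \tensor \mathcal{M}_{1}^{-1}$. Both have positive degree over $X$, so they have no $H^{2}$ on fibers. Represent $R \pr_{\ast} \mathcal{M}_{i}$ by a map of vector bundles $\mathcal{A}_{i} \to \mathcal{B}_{i}$ on $\cN$. The scheme $\Div_{i}$ of divisors of sections of $\mathcal{M}_{i}$ is the zero locus of a section of $\mathcal{B}_{i}(1)$ on the bundle of lines in $\mathcal{A}_{i}$. Refined Euler classes applied to $[\cN]$ define virtual classes on $\Div_{i}$ and on $\Div(u, D) = \Div_{1} \times_{\cN} \Div_{2}$.

\begin{proposition} \label{0024}
Let $F = F(u, D, n_{1}, n_{2})$.
\begin{enumerate}
\item The class $[F]^{\vir}$ is the flat pullback of $[\Div(u, D)]^{\vir}$ capped with the Euler class of the vector bundle $\bigoplus_{i} \mathcal{E}xt^{2}_{\pr}(\Order_{Z_{i}}, \Order(\cD_{i}))$, where $Z_{i}$ is the universal subscheme of length $n_{i}$.
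\item If $\chi(D) < 1 - g$ or $\chi(M - D) < 1 - g$, then $[F]^{\vir} = 0$.
\item If $e(D) = 1$ and $\chi(D) = 1 - g$, then $[\Div_{1}]^{\vir}$ is a zero-cycle of degree $\nu(u, D)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $\chi(-, -)$ for $R \pr_{\ast} R \sheafhom$ in K-theory. The fixed part of $\chi(\cF, \cG)$ is the sum over $i = 1, 2$ of
\[
	\chi(I_{\Gamma_{i}}, \Order_{\Gamma_{i}})
	= R \pr_{\ast} \Order(\cD_{i}) - R \pr_{\ast} \Order + T_{\cS^{[n_{i}]} / U} - \chi(\Order_{Z_{i}}, \Order(\cD_{i})).
\]
So the fixed part of $T^{\vir}$ is
\[
	T_{\cN} + \sum_{i} \bigl( R \pr_{\ast} \Order(\cD_{i}) - 1 + T_{\cS^{[n_{i}]} / U} - \mathcal{E}xt^{2}_{\pr}(\Order_{Z_{i}}, \Order(\cD_{i})) \bigr).
\]
The class in the statement comes from a perfect obstruction theory with the same tangent class. Hence the two virtual classes agree.

(2) The class $[\Div(u, D)]^{\vir}$ is a refined pullback of either of the classes $[\Div_{i}]^{\vir}$, and one of these has negative dimension.

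(3) The pushforward of $[\Div_{1}]^{\vir}$ to $\cN$ is $c_{g}(\mathcal{B}_{1} - \mathcal{A}_{1}) \cap [\cN]$. Let $\theta$ be the theta class of $\Pic^{0}_{X}$. For a normalized Poincar\'e bundle, Grothendieck--Riemann--Roch gives $\ch(\mathcal{A}_{1} - \mathcal{B}_{1}) = \chi(D) - e(D) \theta$. Hence $c_{g}(\mathcal{B}_{1} - \mathcal{A}_{1}) = \theta^{g} / g!$, which has degree one.
\end{proof}

To integrate over the Hilbert schemes, we need the recursion of \cite{EGL01} in the form given in \cite{Voi08}. We include a proof to cover positive characteristic.

\begin{proposition} \label{0025}
Let $S'$ be a smooth projective surface. On $(S')^{l} \times (S')^{[n]}$, take a polynomial in the Chern characters of the $l$ pullbacks of the universal ideal. Its pushforward to $(S')^{l}$ is a polynomial over $\Q$ in the diagonals and the Chern classes of the factors.
\end{proposition}

\begin{proof}
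Set $Y_{0} = \Spec k$ and $I_{0} = \Order_{S'}$. Given a flat family $I_{i}$ of ideals of colength $i$ on $S' \times Y_{i}$, let $Y_{i+1} \to S' \times Y_{i}$ be the scheme of invertible quotients $\mathcal{L}$ of $I_{i}$. Let $I_{i+1}$ be the kernel of the resulting surjection $I_{i} \to \Order_{\Delta} \tensor \mathcal{L}$. A two-term locally free resolution of $I_{i}$ presents $Y_{i+1}$ as a zero locus of relative virtual dimension zero in a projective bundle. This inductively defines classes $[Y_{i}]^{\vir}$ of dimension $2 i$. The pushforward of $c_{1}(\mathcal{L})^{a} \cap [Y_{i+1}]^{\vir}$ is $c_{a}(- I_{i}^{\vee}) \cap ([S'] \times [Y_{i}]^{\vir})$. Since $I_{i+1} = I_{i} - \Order_{\Delta} \tensor \mathcal{L}$ in K-theory, the assertion for $Y_{i+1}$ and $l$ follows from that for $Y_{i}$ and $l + 1$. Hence it holds for $Y_{n}$. Finally, $(S')^{[n]}$ is irreducible of dimension $2 n$ (\cite{Fog68}), and $Y_{n}$ is the ordered configuration space over the locus of reduced subschemes. So $[Y_{n}]^{\vir}$ pushes forward to $n! [(S')^{[n]}]$.
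\end{proof}


\section{Harmonic classes}
\label{0026}

In this section, assume that
\[
	r := b_{2}(S) - \rho(S) > 0.
\]
We will use this assumption to construct classes on $Q$ that distinguish the special components. Fix a prime $\ell \ne p$. For $u \in \Lambda$, let $T_{u} \subset H^{2}(S_{u}, \Q_{\ell}(1))$ be the orthogonal complement of $\NS(S_{u})$. It is a non-degenerate space of dimension $r$. Let $(a_{i})$ and $(a_{i}^{\vee})$ be dual bases of $\NS(S_{u})_{\Q}$, lifted to $\Pic(\cS)_{\Q}$. Set $\Delta_{1} = \Delta_{X} - \{x\} \times X - X \times \{x\}$. Define a codimension two class on $\cS \times_{U} \cS$ by
\[
	\Theta = \Delta_{\cS}
	- \frac{1}{d} (H f \times 1 + 1 \times H f)
	- \frac{1}{d} (\pi \times \pi)^{\ast} \Delta_{1} \cdot (H \times 1 + 1 \times H)
	- \sum_{i} a_{i} \times a_{i}^{\vee}.
\]
Since $H^{1}(S_{u}) = H^{1}(X)$, its cohomology class over $u \in \Lambda$ is the component of the diagonal in $T_{u} \tensor T_{u}$.

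For a class $\gamma$ of codimension $j$ on the $j$-fold fiber power of $\cS$ over $U$, define an equivariant operational class of degree $j$ on $Q$ by
\[
	\Psi(\gamma) = \pr_{\ast} \Bigl( \gamma \cdot \prod_{a = 1}^{j} c_{2}(\cF)_{a} \Bigr),
\]
where the subscript $a$ denotes pullback from the $a$-th factor. The classes $\Psi(\alpha_{i})$ and a fixed multiple of $\Psi(\Theta)$ act on integral Chow groups.

Let $P \in \Z[y_{1}, y_{2}, y_{3}]$ be homogeneous of degree $j \ge 2$. Let $\Box = \sum_{a, b} (\alpha_{a} \cdot \alpha_{b}) \partial_{a} \partial_{b}$. Set
\[
	\Tilde{P}(y, w) = \sum_{i \ge 0} \frac{(-w)^{i} \, \Box^{i} P(y)}{2^{i} \, i! \, r (r + 2) \cdots (r + 2 i - 2)},
	\qquad
	\Psi_{P} = \Tilde{P} \bigl( \Psi(\alpha_{1}), \Psi(\alpha_{2}), \Psi(\alpha_{3}), \Psi(\Theta) \bigr).
\]
There is a positive integer $a_{j}$ with
\begin{equation} \label{0027}
	\log a_{j} = O(j \log j)
\end{equation}
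such that $a_{j} \Psi_{P}$ acts on integral Chow groups.

We have $\Psi_{P} = \Psi(\gamma_{P})$, where $\gamma_{P}$ is the symmetrization of $\Tilde{P}(\alpha_{1}, \alpha_{2}, \alpha_{3}, \Theta)$ formed with exterior products. Over $u \in \Lambda$, the class of $\gamma_{P}$ is a symmetric tensor in $(\langle \alpha_{1}, \alpha_{2}, \alpha_{3} \rangle \oplus T_{u})^{\tensor j}$. If $w$ is the quadratic form on $T_{u}$, then the Laplacian of $w^{i}$ is $2 i (r + 2 i - 2) w^{i - 1}$. Hence $\Tilde{P}$ is harmonic. This means that \emph{the contraction of any two factors of $\gamma_{P}$ is zero}. Also,
\begin{equation} \label{0028}
	\gamma_{P} \cdot D^{\tensor j} = P(y(D)) \qquad \text{for } D \in \NS(S_{u}).
\end{equation}

Define an equivariant line bundle $\zeta$ on $Q$ by $\det \cF \cong \Order(-M) \tensor \zeta^{-1} \tensor \zz$, and denote its first Chern class by the same letter. It has weight zero on the fixed locus. For $m, h \ge 0$ and $F = F(u, D, n_{1}, n_{2})$, set
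\[
	I_{F} = \int_{[F]^{\vir}} \frac{\eta^{m} \zeta^{h} \Psi_{P}}{e(N_{F}^{\vir})} \bigg|_{z = 1},
	\qquad
	N_{F}^{\vir} = \chi(I_{\Gamma_{1}}, \Order_{\Gamma_{2}}) \zz + \chi(I_{\Gamma_{2}}, \Order_{\Gamma_{1}}) \zz^{-1}.
\]

\begin{proposition} \label{0029}
If $P(y(D)) = 0$, then $I_{F} = 0$.
\end{proposition}

\begin{proof}
Write $[\Div(u, D)]^{\vir}$ as a rational combination of images of smooth projective varieties $Y$. By Proposition \ref{0024} (1), we have to integrate over $Y \times S_{u}^{[n_{1}]} \times S_{u}^{[n_{2}]}$. Since $\Pic^{0}_{S_{u}} = \Pic^{0}_{X}$, the classes of $\cD_{1}$ and $\cD_{2}$ on $S_{u} \times Y$ differ from $D$ and $M - D$ by classes from $X \times Y$.

Apply Grothendieck--Riemann--Roch to $\eta$, to $N_{F}^{\vir}$ and to the bundle in Proposition \ref{0024} (1), using a new copy of $S_{u}$ for each pushforward that occurs. Then integrate over the two Hilbert schemes by Proposition \ref{0025}, and over $Y$ using the K\"unneth decomposition. We find that $I_{F}$ is a linear combination of integrals
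\[
	\int_{S_{u}^{j + l}} (\gamma_{P} \tensor 1^{\tensor l}) \cdot (\text{a product of diagonals}) \cdot (\beta_{1} \tensor \dots \tensor \beta_{j + l}),
\]
where each $\beta_{a}$ is a homogeneous element of the subalgebra of $H^{\ast}(S_{u})$ generated by $D$, $H$, $\kappa$, $\pi^{\ast} H^{\ast}(X)$ and $H^{4}(S_{u})$. The degree two part of this subalgebra is spanned by $D$, $H$, $\kappa$ and $f$.

The diagonals partition the $j + l$ factors into blocks. If a block contains three or more of the first $j$ factors, then the integral is zero for degree reasons. If it contains exactly two, then the integral involves a contraction of $\gamma_{P}$, so it is zero. Otherwise, each factor of $\gamma_{P}$ is paired with a class of degree two in the subalgebra. The classes $H$, $\kappa$ and $f$ are orthogonal to the $\alpha_{i}$ and to $T_{u}$. So the integral is a multiple of $\gamma_{P} \cdot D^{\tensor j}$, which is zero by \eqref{0028}.
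\end{proof}

\begin{proposition} \label{0030}
Assume that $e(D) = 1$, $\chi(D) = 1 - g$, $\chi(M - D) = 1 + h$ and $D \cdot (M - D) = c$. Let $F = F(u, D, 0, 0)$ and $F' = F(u, M - D, 0, 0)$. Then
\[
	I_{F} + I_{F'} = \nu(u, D) \, P(y(D)) \, \bigl( \epsilon (d - 1)^{m} + \epsilon' \bigr),
\]
where $\epsilon, \epsilon' \in \{\pm 1\}$ depend only on $j$, $c$, $h$ and $y(D)$.
\end{proposition}

\begin{proof}
Exchanging $\cD_{1}$ and $\cD_{2}$ identifies $F$ with $F'$, together with their virtual classes and $\zeta$. Over a point of $\Div_{1}$, the virtual class of $F$ is that of a linear subspace of dimension $h$ in a projective space, and $\zeta$ is the hyperplane class. By Proposition \ref{0024} (3), $\zeta^{h} \cap [F]^{\vir}$ is a zero-cycle of degree $\nu(u, D)$. So we only need the values of the other classes at a point.

At a point of $F$, we have $c_{2}(\cF) = D \cdot (M - D) - z D$. Hence $\Psi_{P} = (-z)^{j} P(y(D))$ by \eqref{0028}. Also $\eta = (d - 1) z$ by \eqref{0017}. At a point of $F'$, we similarly have $\Psi_{P} = z^{j} P(y(D))$ and $\eta = z$.

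The Euler class of the normal bundle is a power of $z$ times $(-1)^{a}$, where
\[
	a = \chi(I_{\Gamma_{2}}, \Order_{\Gamma_{1}}) = c - \chi(D_{1}) + \chi(\Order) - \kappa \cdot D_{1}
\]
and $D_{1} = D$ or $M - D$. It remains to see that $y(D)$ determines the parity of $\kappa \cdot D$. Since $e(D) = 1$, the vector $y(D)$ determines the numbers $(\varepsilon_{i} - \varepsilon_{0}) \cdot D$. Hence it determines $\sum_{i = 0}^{3} \varepsilon_{i} \cdot D$ modulo $4$.
\end{proof}


\section{Choice of numerical data}

We will now choose $N$, $c$, $h$ and $P$ so that only the components in Proposition \ref{0030} contribute. Let $s \equiv 1 \pmod{d}$ be a large integer, and set
\[
	y^{0} = -(1, s, s^{2}).
\]
All implied constants below are independent of $s$. Let $\mathcal{T}$ be the set of pairs $(u, D)$ with $u \in \Lambda$, $D \in \NS(S_{u})$, $e(D) = 1$, $y(D) = y^{0}$ and $\chi(D) = 1 - g$. It is non-empty: start from a section, adjust $y$ by adding multiples of the $\varepsilon_{i}$, and use $\chi(D + f) = \chi(D) + 1$. Let $\mathcal{T}_{0} \subset \mathcal{T}$ be the subset where $\chi(H - D)$ is maximal.

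\begin{proposition} \label{0031}
The set $\mathcal{T}_{0}$ is non-empty and has $O(1)$ elements. For large $s$, there exist integers $N$, $c$ and $h$ with $N \asymp s^{4}$, $c \asymp s^{4}$ and $0 \le h \le d - 2$ such that the following hold.
\begin{enumerate}
\item For $(u, D) \in \mathcal{T}_{0}$, we have $\chi(M - D) = 1 + h$ and $D \cdot (M - D) = c$.
\item Let $F = F(u, D, n_{1}, n_{2})$ have non-zero virtual class. Then $|y(D)| = O(s^{2})$. If moreover $y(D) \in \Q y^{0}$, then $n_{1} = n_{2} = 0$ and one of $(u, D)$ and $(u, M - D)$ lies in $\mathcal{T}_{0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The orthogonal complement of $H$ and $f$ in $\NS(S_{u})_{\Q}$ is negative definite. Let $v = v(D)$ be the projection of $D$ to it, and set $|v|^{2} = - v \cdot v$. Write $v = v' + v''$, with $v'$ in the span of the $\alpha_{i}$ and $v''$ orthogonal to that span. The vectors $v'$ and $y(D)$ determine each other by a fixed linear isomorphism. Let $e = e(D)$. Then $D - (e / d) M - v$ is a multiple of $f$, and Riemann--Roch gives
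\begin{equation} \label{0032}
	(d - e) \chi(D) + e \chi(M - D)
	= e (d - e) N - \frac{d}{2} |v|^{2} - \frac{d - 2 e}{2} \kappa \cdot v + C(e),
\end{equation}
where $C(e)$ depends only on $e$.

On $\mathcal{T}$, the component $v'$ is a fixed vector $v^{0}$ with $|v^{0}| \asymp s^{2}$. For each $u$ that occurs, $v''$ runs over a coset of a fixed lattice of full rank in the space where it lies. By \eqref{0032}, $\chi(H - D)$ is a constant plus a fixed quadratic function of $v''$ with negative definite leading term. So the maximum is attained at $O(1)$ pairs, all with $|v''| = O(1)$.

For $(u, D) \in \mathcal{T}$, we have $\chi(M - D) = \chi(H - D) + (d - 1) N$. Choose $N$ so that the maximal value is $1 + h$ with $0 \le h \le d - 2$. Then \eqref{0032} gives
\begin{equation} \label{0033}
	\frac{d}{2} |v^{0}|^{2} = (d - 1) N + O(s^{2}),
\end{equation}
so $N \asymp s^{4}$. By the identity
\[
	D \cdot (M - D) = \chi(M) + \chi(\Order) - \chi(D) - \chi(M - D),
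\]
the set $\mathcal{T}_{0}$ is exactly where $D \cdot (M - D)$ is minimal on $\mathcal{T}$. Let $c$ be the minimum. Then $c = d N + O(1)$ and (1) holds.

Let $F$ be as in (2). By Proposition \ref{0024} (2), both $\chi(D)$ and $\chi(M - D)$ are at least $1 - g$. Hence \eqref{0032} gives $|v| = O(s^{2})$ and
\[
	\frac{d}{2} |v|^{2} \le e (d - e) N + O(s^{2}).
\]
Suppose that $y(D) = a y^{0}$. By \eqref{0013}, $a$ is an integer congruent to $e$ modulo $d$. Since $|v| \ge |a| |v^{0}|$, comparison with \eqref{0033} shows that $a^{2} (d - 1) \le e (d - e)$ when $s$ is large. Set $e' = \min(e, d - e)$. As $|a| \ge e'$, we get $e' (d - 1) \le d - e'$, so $e' = 1$. Thus $(e, a) = (1, 1)$ or $(d - 1, -1)$. Replacing $D$ by $M - D$ if necessary, we may assume the former.

Then $D = D' + i f$ with $(u, D') \in \mathcal{T}$ and $i \ge 0$. We have
\[
	c \ge D \cdot (M - D) = D' \cdot (M - D') + i (d - 2) \ge c + i (d - 2).
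\]
Hence $i = 0$, $(u, D) \in \mathcal{T}_{0}$ and $n_{1} + n_{2} = 0$.
\end{proof}

\begin{proposition} \label{0034}
Let $C > 0$ be a constant. There exists a homogeneous $P \in \Z[y_{1}, y_{2}, y_{3}]$ of degree $2 \le j = O(s^{3})$ that vanishes at all $y \in \Z^{3} \setminus \Q y^{0}$ with $|y| \le C s^{2}$ and satisfies
\[
	P(y^{0}) \ne 0, \qquad \log |P(y^{0})| = O(s^{3} \log s).
\]
\end{proposition}

\begin{proof}
A non-zero integer vector orthogonal to $y^{0}$ has length at least $s$, since its first non-zero coordinate is divisible by $s$. Let $y$ be as in the statement. The integer vectors orthogonal to $y$ form a rank two lattice of covolume at most $|y|$. By Minkowski's theorem, it contains independent vectors $a, a'$ with $|a| \le |a'|$ and $|a| |a'| \le 2 C s^{2}$. In particular, $|a| = O(s)$. If $a \cdot y^{0} = 0$, then $|a| \ge s$, so $|a'| = O(s)$, and $a' \cdot y^{0} \ne 0$ because $y \notin \Q y^{0}$. In either case, some integral linear form of length at most $C' s$ vanishes at $y$ and not at $y^{0}$, where $C' \ge 1$ depends only on $C$. Let $P$ be the product of all integral linear forms of length at most $C' s$ that do not vanish at $y^{0}$.
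\end{proof}


\section{Picard numbers: general base field case}
\label{0022}

Let $k$ be any perfect field of characteristic $p > 0$. We can now combine the previous sections.

\begin{theorem} \label{0019}
Let $E / K$ be an elliptic curve with bad reduction somewhere, and let $S$ be its minimal model. If $\mu_{E/K} = p_{g}$, then $\rho(S_{\closure{k}}) = b_{2}(S_{\closure{k}})$.
\end{theorem}

\begin{proof}
The formation of the Tate--Shafarevich scheme commutes with algebraic extensions of $k$. So we may assume that $k$ is algebraically closed. Suppose that $\rho(S) < b_{2}(S)$, so that Section \ref{0026} applies.

Let $s \equiv 1 \pmod{d}$ be large. Take $N$, $c$ and $h$ from Proposition \ref{0031}. Take $P$ from Proposition \ref{0034}, with $C$ the implied constant in Proposition \ref{0031} (2). Consider the integral class
\[
	Z = a_{j} \zeta^{h} \Psi_{P} \cap [Q]^{\vir} \in A^{\Gm}_{\delta}(Q).
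\]
By Proposition \ref{0016}, we have $\delta = 2 c - O(s^{3})$. Let $m = \delta - 1$ or $\delta - 2$.

By virtual localization, the number $I$ in Proposition \ref{0018} is $a_{j}$ times the sum of the $I_{F}$ over all $F = F(u, D, n_{1}, n_{2})$. By Propositions \ref{0029} and \ref{0031}, only $F(u, D, 0, 0)$ and $F(u, M - D, 0, 0)$ with $(u, D) \in \mathcal{T}_{0}$ contribute. Hence Proposition \ref{0030} gives
\[
	I = a_{j} \, P(y^{0}) \, \bigl( \epsilon (d - 1)^{m} + \epsilon' \bigr) \sum_{(u, D) \in \mathcal{T}_{0}} \nu(u, D).
\]
The last sum is a positive integer of size $O(1)$. For one of the two values of $m$, we have $\epsilon (d - 1)^{m} + \epsilon' \equiv \pm 2 \pmod{d}$. This number has $p$-adic valuation at most one, since $4 p \mid d$. For this $m$, the bound \eqref{0027} and Proposition \ref{0034} show that $I \ne 0$ and
\[
	v_{p}(I) = O(s^{3} \log s).
\]
On the other hand, Proposition \ref{0018} gives
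\[
	v_{p}(I) \ge m - c - C_{1} = c - O(s^{3}).
\]
Since $c \asymp s^{4}$, this is a contradiction for large $s$.
\end{proof}

\begin{remark}
If $\mu_{E/K} < p_{g}$, then the proof of Proposition \ref{0018} still works. But the scheme $\cN$ of Section \ref{0023} then has excess dimension, and the number $\nu(u, D)$ in Proposition \ref{0030} is replaced by zero. This is where the hypothesis is needed.
\end{remark}


\section{The BSD conjecture: finite base field case}

Let $k$ be finite with $q$ elements. We will deduce the remaining statements of the introduction.

\begin{theorem} \label{0020}
Let $E / K$ be an elliptic curve such that $L(E, t)$ is supersingular. Then the Birch--Swinnerton-Dyer conjecture holds for $E$, including the finiteness of the Tate--Shafarevich group and the leading coefficient formula.
\end{theorem}

\begin{proof}
By \cite{Tat66a} and \cite{KT03}, it is enough to prove the Tate conjecture for divisors on $S$. If $E$ has good reduction everywhere, then it is isotrivial. So $S$ is dominated by a product of curves, and the result follows from \cite{Tat66b}.

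Assume that $E$ has bad reduction somewhere. Then $L(E, t)$ is a polynomial. The $\mu$-invariant formula, proved for Jacobians in \cite[Corollary 3.4.1]{LLSTT21}, reads
\[
	\mu_{E/K} = p_{g} - \sum_{v_{q}(a) < 1} (1 - v_{q}(a)),
\]
where $a$ runs over the reciprocal roots of $L(E, t)$ and $v_{q}$ is a $p$-adic valuation with $v_{q}(q) = 1$. The sum is empty by assumption. Hence $\mu_{E/K} = p_{g}$. By Theorem \ref{0019}, the group $H^{2}(S_{\closure{k}}, \Q_{\ell}(1))$ is spanned by divisor classes. Taking Galois invariants gives the Tate conjecture for $S$.
\end{proof}

Conversely, if the sum is empty, then the numbers $a / q$ are algebraic integers all of whose conjugates have absolute value one. So they are roots of unity. This is the equivalence stated in the introduction.

\begin{theorem} \label{0021}
Let $S'$ be a supersingular smooth projective surface over an algebraically closed field $k'$ of characteristic $p$. Assume one of the following.
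\begin{enumerate}
\item $S'$ is a minimal elliptic surface with a section and a singular fiber.
\item $k' = \closure{\mathbb{F}}_{p}$ and $S'$ is not of general type.
\end{enumerate}
Then $\rho(S') = b_{2}(S')$.
\end{theorem}

\begin{proof}
We first treat (2). Choose a model over a large finite field with $q$ elements. The eigenvalues of Frobenius on $H^{2}$ are $q$ times roots of unity, so it is enough to prove the Tate conjecture over all finite extensions. If $S'$ is elliptic, then the reciprocal roots of the numerator of the $L$-function of its Jacobian are among these eigenvalues. Hence the conjecture follows from Theorem \ref{0020} and \cite{Tat66a}, \cite{Gro68}. By classification, the other surfaces are birational to ruled, quasi-elliptic, Enriques, abelian or K3 surfaces. The first two types are uniruled and hence have $\rho = b_{2}$ (\cite{Shi74}), and Enriques surfaces have genus one fibrations. For abelian surfaces, use \cite{Tat66b}. For K3 surfaces, use \cite{Mad15} and \cite{KM16}.

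For (1), spread $S'$ out to a family of such elliptic surfaces over a smooth variety over $\closure{\mathbb{F}}_{p}$. Newton polygons rise under specialization, so all fibers are supersingular. Their Picard schemes are smooth, with $\Pic^{\tau}$ the relative Jacobian of the base curve. By \cite[Theorem 1.1]{Art74}, the Picard number is constant in such a family. The closed fibers have $\rho = b_{2}$ by (2).
\end{proof}


\end{document}
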